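\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Power Savings in the Mean-Value Form of Burgess's Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

For a primitive character $\chi$ to modulus $q>1$ put
\[S(N;H):=\sum_{N<n\le N+H}\chi(n).\]
Burgess \cite{bur2}, \cite{bur3} proved that
\begin{equation}\label{burgess}
S(N;H)\ll_{\ep,r}H^{1-1/r}q^{(r+1)/(4r^2)+\ep}
\end{equation}
for every $N$, where $r$ is a positive integer and either $r\le3$ or $q$ is
cube-free. Heath-Brown \cite{HB} turned this into a mean-value estimate. Let
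$H\le q$ be a positive integer, take integers
\begin{equation}\label{space}
0\le N_1<\dots<N_J<q,\qquad N_{j+1}-N_j\ge H,
\end{equation}
and write
\[T_j:=\max_{h\le H}|S(N_j;h)|.\]
This notation is in force throughout. Under the same conditions on $r$ and
$q$, and for $H\ge q^{1/(2r)+\ep}$, Heath-Brown's theorem gives
\begin{equation}\label{hb}
\sum_{j=1}^JT_j^{3r}\ll_{\ep,r}H^{3r-3}q^{3/4+3/(4r)+\ep}.
\end{equation}
Shao \cite[Theorem 1.1]{Shao} then obtained the stronger bound
\begin{equation}\label{shao}
\sum_{j=1}^JT_j^{2r}\ll_{\ep,r}H^{2r-2}q^{1/2+1/(2r)+\ep}.
\end{equation}
This holds if $r=1$, and also if $H\ge q^{1/(2r)}$ and either $r\le 3$ or $q$
is cube-free. Both estimates reduce to (\ref{burgess}) when $J=1$. We shall
lower the power of $q$ in them, and hence in (\ref{burgess}) as well. Our
first result extracts a saving from any divisor of $q$ that is not too large.

\begin{theorem}\label{t1}
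Let $r\ge2$ be even, and suppose that $r=2$ or that $q$ is cube-free. Let $d$
be a divisor of $q$ with $d\le q^{1/(r+1)}$.
\begin{enumerate}
\item[(i)] If $H\ge d^{1/2}q^{1/(2r-2)}$, or if $J=1$, then
\[\sum_{j=1}^JT_j^{2r}\ll_{\ep,r}H^{2r-2}q^{1/2+1/(2r)+\ep}\,d^{-1/(2r)}.\]
\item[(ii)] If $H\ge q^{1/(2r)}$, and $d\le q^{1/5}$ in the case $r=2$, then
\[\sum_{j=1}^JT_j^{3r}\ll_{\ep,r}H^{3r-3}q^{3/4+3/(4r)+\ep}\,d^{-3/(4r)}.\]
\end{enumerate}
\end{theorem}

By the sieve, the integers $q$ with no divisor between $q^{\eta}$ and
$q^{1/(r+1)}$ have upper density $O_r(\eta)$, so a typical modulus admits a
power saving. For $r=2$ and $J=1$ the bound is
$H^{1/2}q^{3/16+\ep}d^{-1/16}$, which moves from the Burgess exponent $3/16$
to the Weyl exponent $1/6$ as $d$ grows from $1$ to $q^{1/3}$.

When $r=2$ we can also treat moduli with no such divisor, for instance
$q=p^2$ or a product of two primes of similar size. We then save a power for
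every modulus that is not essentially prime.

\begin{theorem}\label{t2}
There is an absolute constant $c>0$ such that, for every $q>1$,
\[S(N;H)\ll_{\ep}H^{1/2}q^{3/16+\ep}(q/P)^{-c}\]
uniformly in $N$, where $P$ is the largest prime factor of $q$. If
$H\ge q^{1/4}$ then also
\[\sum_{j=1}^JT_j^{6}\ll_{\ep}H^{3}q^{9/8+\ep}(q/P)^{-2c}.\]
\end{theorem}

For long intervals no factorization is needed, and primes are included.

\begin{theorem}\label{t3}
If $q$ is cube-free and $r\ge3$ is an integer then
\[\sum_{j=1}^JT_j^{2r}\ll_{\ep,r}H^{2}q^{r-3/2+1/(2r-2)+\ep}.\]
\end{theorem}

Thus the eighth moment is $O_\ep(H^2q^{8/3+\ep})$, where (\ref{shao}) yields
$H^4q^{3/2+\ep}$ and $q^{4+\ep}$. For $H=q^{\theta}$ with any fixed
$\theta\in(7/12,3/4)$, a suitable $r$ makes the bound smaller by a power of $q$
than the $2r$-th power of every case of (\ref{burgess}), including the
P\'olya--Vinogradov inequality.

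One would like a power saving for all $q$ and all $r\ge2$, and we have not
achieved this. We improve nothing for prime $q$ with $H\le q^{7/12}$. For odd
$r$ one can apply Cauchy's inequality to Theorem \ref{t1}(i) for $r-1$ and
$r+1$, where both apply, but this beats (\ref{shao}) only if $d>q^{1/r^2}$.

Other improvements on (\ref{burgess}) are known for special moduli or special
intervals. Heath-Brown's $q$-analogue of van der Corput's method \cite{HB78}
gives in essence the bound $H^{1/2}q^{\ep}(d^{1/2}+(q/d)^{1/4})$, which lowers
the exponent $3/16$ only if $q^{1/4}<d<q^{3/8}$. Much more is true when all
prime factors of $q$ are small; see Graham and Ringrose \cite{GR} and Chang
\cite{Chang}. For $N=0$ one can appeal to $L$-functions, using the Weyl bound
of Petrow and Young \cite{PY} or a zero-free region. Kerr, Punch and Trudgian
\cite{KPT} discuss recent progress of the latter kind, and remove the factor
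$q^\ep$ from (\ref{burgess}) for prime $q$, $N=0$ and $r\ge 2$. Our concern is
with intervals in arbitrary position. For $J=1$ and prime $q$, Theorem
\ref{t3} amounts to the Fourier dual of Burgess's bound for partial Gauss sums
\cite{bur4} (see also \cite{HBP}, and \cite{FKMRRS} for such transfers). What
we add there is the mean value.

Theorems \ref{t1} and \ref{t2} rest on two key lemmas.

\begin{lemma}\label{key1}
Let $r,q,d$ be as in Theorem \ref{t1}, and put $B=d^{1/2}(q/d)^{1/(2r)}$. Then
for every $H\le q$ we have
\[\sum_{j:\ T_j>q^{\ep}(BH)^{1/2}}T_j^{2r}\ll_{\ep,r}
H^{2r-2}q^{1/2+\ep}(q/d)^{1/(2r)}.\]
\end{lemma}

\begin{lemma}\label{key2}
There is an absolute constant $\eta\in(0,1/6)$ with the following property. If
$q=dp$ with $d,p$ prime and $q^{1/3}<d\le p$, then
$S(N;H)\ll H^{1/2}q^{3/16-\eta}$ for all $N$ and $H$.
\end{lemma}

After the preparations of \S2 we prove Lemma \ref{key1} in \S3. A differencing
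step as in \cite{HB78} removes $d$ from the modulus, and Burgess's method is
then applied to the off-diagonal terms alone. Theorem \ref{t3} is proved in
\S4. In \S5 we obtain Lemma \ref{key2} by adding an amplifier, in the sense of
Friedlander and Iwaniec \cite{FI} and Duke, Friedlander and Iwaniec
\cite{DFI}, to the differencing step. When $d$ is near $q^{1/2}$ this just
recovers the exponent $3/16$, and the saving comes from further cancellation
in the dual sums. Theorems \ref{t1} and \ref{t2} are deduced in \S6.

From now on implied constants may depend on $r$ and $\ep$, and $q$ is large in
terms of these. The small positive number $\ep$ may be multiplied by a
constant between one occurrence and the next. We write $e(x)=e^{2\pi ix}$, and
$\|\xi\|$ for the distance from $\xi$ to $\Z$. We often use the bound
\begin{equation}\label{gcd}
\sum_{0<|u|\le U}(q,u)\ll q^{\ep}U.
\end{equation}

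\section{Smoothing and Preliminary Mean Values}

Fix a real even Schwartz function $\rho$ whose Fourier transform $\hat\rho$
equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For $K\ge1$ put
\[S_K(x):=\sum_{n\in\Z}\rho(n/K)\chi(x+n),\qquad \rho_K(n):=K^{-1}\rho(n/K).\]
For a function $w$ on $\Z$ we write $\hat w(\xi)=\sum_nw(n)e(n\xi)$. By Poisson
summation $\widehat{\rho_K}(\xi)$ vanishes for $\|\xi\|>2/K$, and if $K\ge4$ it
equals $1$ for $\|\xi\|\le1/K$. The first lemma reduces our problem to the
smooth sums $S_K$.

\begin{lemma}\label{smooth}
Let $s,V\ge1$ and $R\ge0$, and suppose that
\[\sum_{x\bmod q,\ |S_K(x)|>V}|S_K(x)|^s\le KR\qquad(1\le K\le H).\]
Then, for a suitable absolute constant $C$,
\[\sum_{j:\ T_j>CV\log q}T_j^s\ll_s R(\log q)^s.\]
\end{lemma}

We may assume that $H\ge8$. Let $T_j$ be attained on $I_j=(N_j,N_j+h_j]$. Let
$K$ run over the numbers $2^{-i}H\ge8$ with $i\ge0$, and set
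\[w_{j,H}=1_{I_j}*\rho_H,\qquad w_{j,K}=1_{I_j}*(\rho_K-\rho_{2K})\quad(K<H).\]
Then $\sum_Kw_{j,K}$ differs from $1_{I_j}$ by $O(1)$ in $\ell^1(\Z)$. As
$\rho_K-\rho_{2K}$ has sum zero, we have
\[w_{j,K}(x)\ll(1+|x-N_j|/K)^{-2}+(1+|x-N_j-h_j|/K)^{-2},\]
and this clearly holds for $K=H$ too. Using (\ref{space}) we deduce that
\[\sum_{x\in\Z}|w_{j,K}(x)|\ll K,\qquad\sum_j\sum_{k\in\Z}|w_{j,K}(x+kq)|\ll1.\]
Comparing Fourier transforms shows that $w_{j,K}=w_{j,K}*\rho_{K/2}$. Hence
\[T_j\ll V\log q+\sum_KK^{-1}\sum_{x\in\Z,\ |S_{K/2}(x)|>V}
|w_{j,K}(x)S_{K/2}(x)|,\]
and the lemma follows from H\"older's inequality.

Next we record a form of Burgess's bound for complete sums \cite{bur2}. The
exponent $1/2$ on the common factor will matter. Here $\chi^{-1}$ means
$\bar\chi$.

\begin{lemma}\label{weil}
Let $q$ be cube-free. For integers $n_1,\dots,n_{2r}$ and signs
$\sigma_i=\pm1$ put $\Delta=\prod_{i\ge2}(n_i-n_1)$. Then
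\[\sum_{x\bmod q}\prod_{i=1}^{2r}\chi^{\sigma_i}(x+n_i)\ll
q^{1/2+\ep}(q,\Delta)^{1/2}.\]
\end{lemma}

By multiplicativity it is enough to prove this, without the $\ep$, when $q=p$
or $p^2$, where $p>2r$ and $q\nmid\Delta$. For $q=p$ it is Weil's bound. For
$q=p^2$ we have $\chi(1+pz)=e(\vartheta z/p)$ with $p\nmid\vartheta$. The sum
over a class $x\bmod p$ therefore vanishes unless
$\sum_i\sigma_i/(x+n_i)=0$ in $\F_p$. If this rational function is non-zero,
the whole sum is $O(p)$. Otherwise the $n_i$ fall into pairs that are
congruent modulo $p$ and carry opposite signs. Then $p\,\|\,\Delta$, so the
partner of $n_1$ is the only other $n_i$ in its class modulo $p$, and it is
not congruent to $n_1$ modulo $p^2$. The summand is now $e(R(x)/p)$ for a
rational function $R$ with a simple pole at $-n_1$, and Weil's bound gives
$O(p^{3/2})$, as required.

Now let $q$ be arbitrary, let $d\mid q$, and put $Q=q/d$. Write $q=q_1q_2$,
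where $q_2$ is the largest divisor of $q$ composed of primes dividing $Q$.
Thus $q_2=d_2Q$ and $d=q_1d_2$ for some $d_2$. We factor $\chi=\chi_1\psi$,
with $\chi_1$ and $\psi$ primitive to moduli $q_1$ and $q_2$, and define
\[F_h(x):=\psi(x+dh)\bar\psi(x).\]
This equals $\psi(1+dh\bar x)$ if $(x,Q)=1$ and is zero otherwise, so it has
period $Q$. Moreover
\begin{equation}\label{dil}
F_{ah}(x)=F_h(\bar ax)\qquad\mbox{if }(a,Q)=1.
\end{equation}
We recall the standard fact that a primitive character $\psi$ to modulus $m$
satisfies
\begin{equation}\label{prim}
\sum_y\psi(u+ty)=0\qquad\mbox{if }m\nmid t,
\end{equation}
when $y$ runs over a full period.

\begin{lemma}\label{corr}
For all integers $h,u$ we have
\begin{equation}\label{mean}
\sum_{x\bmod Q,\ (x+u,Q)=1}F_h(x)\ll q^{\ep}(Q,h).
\end{equation}
If $h,h'\ge1$ and $\Delta=hh'l(l+dh'-dh)(h+h')/(h,h')$ then
\begin{equation}\label{cor2}
\sum_{x\bmod Q}F_h(x)\overline{F_{h'}(x+l)}\ll q^{\ep}Q^{1/2}(Q,\Delta)^{1/2}.
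\end{equation}
\end{lemma}

Both sums factor over the prime powers $p^n\,\|\,Q$, and we consider one
factor, with $\psi$ now denoting the component at $p$. In (\ref{mean}) we are
summing $\psi(1+dhy)$ over $y\bmod p^n$, with at most two classes modulo $p$
omitted. By (\ref{prim}) the full sum vanishes unless $p^n\mid h$, and the sum
over one class vanishes unless $p^{n-1}\mid h$. This proves (\ref{mean}).

For (\ref{cor2}) we may suppose that $p^v\,\|\,\Delta$ with $v<n$, and we must
bound the local sum $\Sigma$ by $O(p^{(n+v)/2})$. The summand is $\psi(f(x))$,
where
\[f(x)=\frac{(x+dh)(x+l)}{x(x+l+dh')}\]
and all four linear factors are prime to $p$. First let $n=1$, so that
$p\nmid\Delta$. If $p\nmid d$ then $f$ has a simple zero or pole modulo $p$.
If $p\mid d$ the summand is $e(\vartheta(h\bar x-h'\overline{(x+l)})/p)$ with
$p\nmid\vartheta$. In either case Weil's bound applies.

Now let $n\ge2$ and $m=[n/2]$. We have $f'/f=dR$, where
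\[R(x)=\frac{U(x)}{x(x+dh)(x+l)(x+l+dh')}\]
and $U(x)=(h'-h)x^2-2hlx-hl(l+dh')$. The discriminant $4hh'l(l+dh'-dh)$ of $U$
divides $4\Delta$. Hence the number $\nu(j)$ of roots of $U$ modulo $p^j$ is
$O(p^{v/2})$ for every $j$. (Remove the content of $U$. Then either one can
complete the square, or there is at most one root.) For $p\mid z$ we have
\[f(x+z)/f(x)\equiv1+dzR(x)\pmod{dz^2}\]
in $\Z_p$. Summing over multiples $z$ of $p^{n-m}$ and using (\ref{prim}) gives
$|\Sigma|\le p^{n-m}\nu(m)$. This suffices if $n$ is even or $p\le3$.

If $n=2m+1$ and $p\ge5$, the Taylor expansion of the $p$-adic logarithm gives
\[\psi(f(x+p^my))=\psi(f(x))\,
e\left(\frac{\vartheta R(x)y}{p^{m+1}}+\frac{\vartheta\bar2R'(x)y^2}{p}\right)\]
with $p\nmid\vartheta$. The sum over $y\bmod p^{m+1}$ vanishes unless
$p^m\mid U(x)$. It has modulus at most $p^{m+1/2}$ unless $p\mid R'(x)$ and
$p^{m+1}\mid R(x)$, in which case $p^{m+1}$ divides $U$ on the whole class
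$x\bmod p^m$. Thus $|\Sigma|\le p^{m+1/2}\nu(m)+p^m\nu(m+1)$, which completes
the proof.

These estimates lead to the mean value that we need in \S3.

\begin{lemma}\label{moment}
Let $r$ be even, and suppose that $r=2$ or that $q$ is cube-free. Let $g,B_0$
be positive integers and put $D=gdB_0$. If $|\gamma_{b,l}|\le1$ then
\[\sum_{x\bmod Q}\Big|\sum_{b=1}^{2B_0}\sum_{l=1}^{D}\gamma_{b,l}F_{gb}(x+l)
\Big|^r\ll q^{\ep}\{Q(B_0D)^{r/2}+gQ^{1/2}(B_0D)^r\}.\]
\end{lemma}

Suppose first that $q$ is cube-free. We expand the $r$-th power, and view each
term as a multigraph on a set of integers, with $r$ edges
$\{l_i,l_i+gdb_i\}$. If no vertex has degree $1$, there are at most $r$
vertices and $k\le r/2$ components. Such a graph is determined, up to $O(1)$
choices, by one vertex in each component and the lengths of the edges of a
spanning forest. Since $D^kB_0^{r-k}\le(B_0D)^{r/2}$, these terms contribute
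$O(Q(B_0D)^{r/2})$.

In the remaining terms we may assume that an end $n_1$ of the first edge has
degree $1$. Put $u_i=l_i-n_1$. We apply Lemma \ref{weil} to $\psi$ and divide
by $q_2/Q=d_2$. Since $(q_2,dm)=d_2(Q,m)$ for any $m$, the sum over $x$ is
\[\ll q^{\ep}Q^{1/2}(Q,gb_1)^{1/2}\prod_{i=2}^r(Q,u_i)^{1/2}(Q,u_i+gdb_i)^{1/2}.\]
Here $u_i$ and $u_i+gdb_i$ are non-zero and $O(D)$. By Cauchy's inequality and
(\ref{gcd}), the sum over each $l_i$ with $i\ge2$ is $O(q^{\ep}D)$. Summing
over the other variables then gives the stated bound.

For $r=2$ and general $q$ we meet the sums (\ref{cor2}) with $h=gb$, $h'=gb'$
and $|l|<D$, each at most $D$ times. If $l=0$ or $l=d(h-h')$, the sum is of the
form (\ref{mean}) with $h-h'$ in place of $h$. These terms contribute
$O(q^{\ep}D(QB_0+gB_0^2))$. For the others we use
\[(Q,\Delta)\le g^2(Q,b)(Q,b')(Q,b+b')(Q,l)(Q,l+dh'-dh).\]
Summing over $l$ and then over $b,b'$, by Cauchy's inequality and (\ref{gcd}),
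we obtain $O(q^{\ep}gQ^{1/2}B_0^2D^2)$. This proves the lemma.

\section{Burgess's method with a divisor}

We shall use Burgess's averaging over dilations in the form of an inequality
for arbitrary periodic functions. The case $s=2$ of the argument is in essence
Shao's \cite[\S3]{Shao}. In this section
$\|G\|_s^s=\sum_{x\bmod Q}|G(x)|^s$.

\begin{lemma}\label{amp}
Let $s\ge2$, $K\ge1$ and $1\le Z\le q$, and let $D$ be a positive integer. Let
$a$ run over the positive integers up to $ZK/D$ that are prime to $Q$. Suppose
that $\sum_n|w_a(n)|\le1$, and that $\hat w_a(\xi)=0$ for $\|\xi\|>4/K$. For a
function $G$ of period $Q$ and mean value $G_0$ put
\[G_a(x)=\sum_nw_a(n)\{G(\bar a(x+n))-G_0\}.\]
Then
\[\sum_a\|G_a\|_s^s\ll_s q^{\ep}Z^{s+1}\max_{|\gamma_l|\le1}
\Big\|D^{-1}\sum_{l=1}^D\gamma_lG(\,\cdot+l)\Big\|_s^s.\]
\end{lemma}

To prove this, write $G(x)=\sum_{u\bmod Q}\beta(u)e(ux/Q)$. Then
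\[G_a(x)=\sum_m\beta(am)\hat w_a(m/Q)e(mx/Q),\]
where $-Q/2<m\le Q/2$ and $0<|m|\le4Q/K$. As $0<|am|\le4ZQ/D$, each residue
modulo $Q$ arises from $O(q^{\ep}Z)$ pairs $a,m$. Parseval's identity therefore
gives
\begin{equation}\label{rt}
\sum_a\|G_a\|_s^s\ll_s q^{\ep}Z\|G\|_s^s
\end{equation}
for $s=2$. Since $\|G_a\|_\infty\le2\|G\|_\infty$, the Riesz--Thorin theorem
extends (\ref{rt}) to all $s\ge2$.

Let $\omega=\rho_{D/4Z}$ if $D\ge16Z$, and otherwise let $\omega$ be the unit
mass at $0$. Replacing $G$ by $G*\omega$ leaves each coefficient $\beta(am)$
unchanged, so we may make this replacement on the right of (\ref{rt}). We have
$\omega(l)\ll ZD^{-1}(1+|l|/D)^{-2}$, and the lemma follows on splitting the
convolution into blocks of length $D$.

The differencing step is supplied by the next lemma. Its sum over $k$ allows
for the possibility that many of our intervals coincide modulo $Q$.

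\begin{lemma}\label{bessel}
For any absolutely summable sequence $\gamma_n$ we have
\[\sum_{k\bmod d}\Big|\sum_n\gamma_n\chi(n+kQ)\Big|^2\le
d\sum_{u\bmod d}\Big|\sum_{n\equiv u\bmod d}\gamma_n\psi(n)\Big|^2.\]
\end{lemma}

We may let $k$ run independently modulo $q_1$ and $d_2$. If $(nn',Q)=1$ then
\[\sum_{k\bmod d_2}\psi(n+kQ)\bar\psi(n'+kQ)
=\sum_{y\bmod d_2}\psi(n\overline{n'}+(n-n')Qy).\]
By (\ref{prim}) this is $d_2\psi(n)\bar\psi(n')$ if $d_2\mid n-n'$, and zero
otherwise. Hence the left side in the lemma equals
\[d_2\sum_{u\bmod d_2}\ \sum_{y\bmod q_1}
\Big|\sum_{n\equiv u\bmod d_2}\gamma_n\psi(n)\chi_1(n+y)\Big|^2.\]
The matrix $(\chi_1(n+y))_{n,y\bmod q_1}$ has norm $q_1^{1/2}$, since its
singular values are the absolute values of Gauss sums. This gives the result.

We can now prove Lemma \ref{key1}. The condition $d\le q^{1/(r+1)}$ says that
$B\ge d$. Thus $B_0:=[B/d]$ satisfies
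\[B_0\ge1,\qquad dB_0\asymp B,\qquad dB_0^2\asymp Q^{1/r}.\]
Let $1\le K\le H$ and
\[\cT(x):=\sum_{k\bmod d}|S_K(x+kQ)|^2.\]
We apply Lemma \ref{bessel} and split each class modulo $d$ into $b$ classes
modulo $db$. For any positive integer $b$, Cauchy's inequality yields
\[\frac{\cT(x)}{db}\le\sum_{a\in\Z}\sum_n\rho\Big(\frac nK\Big)
\rho\Big(\frac{n+dab}K\Big)F_{ab}(x+n).\]
We sum this over $B_0<b\le2B_0$. The term $a=0$ is $O(K)$ for each $b$, and the
terms $\pm a$ are complex conjugates. Those with $|a|>ZK/(dB_0)$ are
negligible, where $Z=q^{\ep}$. We write each remaining positive value of $a$
as $ga$, with $g$ composed of primes dividing $Q$ and the new $a$ prime to
$Q$. By Rankin's trick there are $O(q^{\ep})$ values of $g$. With
\[D=gdB_0,\qquad A=ZK/D,\]
we obtain from (\ref{dil}) that
\[\cT(x)\ll BK+d\sum_g|E_g(x)|,\]
where
\[E_g(x)=\sum_{\substack{a\le A\\ (a,Q)=1}}\sum_n\rho\Big(\frac nK\Big)
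\sum_{B_0<b\le2B_0}\rho\Big(\frac{n+gdab}K\Big)F_{gb}(\bar a(x+n)).\]

Put $\Phi_t=\sum_{B_0<b\le t}F_{gb}$. Since $gda/K\le Z/B_0$, partial summation
in $b$ gives
\[E_g(x)=ZK\int\sum_a\sum_nw_{a,t}(n)\Phi_t(\bar a(x+n))\,d\lambda(t),\]
where $\lambda$ is a positive measure of mass $O(1)$ on $[B_0,2B_0]$, and
$\sum_n|w_{a,t}(n)|\le1$. Each $w_{a,t}(n)$ is a constant multiple of
$\rho(n/K)$ times a translate of $\rho(n/K)$ or $\rho'(n/K)$. It therefore
satisfies the hypotheses of Lemma \ref{amp}.

By (\ref{mean}) and (\ref{gcd}) the mean value of $\Phi_t$ is
$O(q^{\ep}gB_0/Q)$. Its contribution to $dE_g(x)$ is $O(q^{\ep}K^2/Q)$, which is
$O(q^{\ep}BK)$ because $K/Q\le d\le B$. Let $E_g^*$ be what remains of $E_g$ when
these mean values are subtracted. We use Minkowski's inequality for $t$ and
H\"older's inequality for $a$, followed by Lemmas \ref{amp} and \ref{moment}.
This produces
\[\|E_g^*\|_r^r\ll q^{\ep}K^rA^{r-1}D^{-r}\{Q(B_0D)^{r/2}+gQ^{1/2}(B_0D)^r\}.\]
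Since $(B_0D)^{r/2}\gg Q^{1/2}$, the second term dominates. Thus
\[\|dE_g^*\|_r^r\ll q^{\ep}K^r\Big(\frac K{gB}\Big)^{r-1}gQ^{1/2}B^r
\ll q^{\ep}K^{2r-1}BQ^{1/2}.\]

We have shown that $\cT(x)\ll q^{\ep}BK+d\sum_g|E^*_g(x)|$. Take
$V=q^{\ep}(BH)^{1/2}$, with $\ep$ enlarged so that the first term can be dropped
whenever $\cT(x)>V^2$. Then
\[\sum_{\substack{x\bmod q\\ |S_K(x)|>V}}|S_K(x)|^{2r}\le
\sum_{\substack{x\bmod Q\\ \cT(x)>V^2}}\cT(x)^r\ll q^{\ep}K^{2r-1}BQ^{1/2}.\]
As $BQ^{1/2}=q^{1/2}Q^{1/(2r)}$, Lemma \ref{key1} follows from Lemma
\ref{smooth}.

\section{Long intervals}

Here we prove Theorem \ref{t3}. By Lemma \ref{smooth} with $V=1$, and the
bound $J\le q$, it is enough to show that
\begin{equation}\label{long}
\sum_{x\bmod q}|S_K(x)|^{2r}\ll K^3q^{r-3/2+1/(2r-2)+\ep}\qquad(1\le K\le q).
\end{equation}
For $K\le q^{1/(2r)}$ the trivial bound $qK^{2r}$ suffices, since $r\ge3$. For
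$q^{1/(2r)}<K\le q^{1/2}$ we split $[0,q)$ into classes modulo
$\lceil K\rceil$ and apply (\ref{shao}) to each. With partial summation this
gives $O(K^{2r-1}q^{1/2+1/(2r)+\ep})$, which also suffices.

Suppose then that $M:=q/K<q^{1/2}$. By Poisson summation we have
$|S_K(x)|=Kq^{-1/2}|f(x/q)|$, where
\[f(\alpha)=\sum_m\bar\chi(m)\hat\rho(m/M)e(m\alpha).\]
Put $s=2r$. The trigonometric polynomial $|f|^s$ has degree less than $q$, so
that $\sum_x|f(x/q)|^s=q\int_0^1|f|^s$. In this section we write
$B=[q^{1/(2r-2)}]\le q^{1/4}$. Then (\ref{long}) reduces to
\begin{equation}\label{dual}
\int_0^1|f|^s\ll M^{s-3}q^{1/2+\ep}B.
\end{equation}
The integral is trivially $O(M^{s-1})$, so we may assume that $M^2>q^{1/2}B$.
Then $A:=M/B\ge q^{1/8}$, and there are $\gg A/\log q$ primes $a\in(A/2,A]$ not
dividing $q$.

For each such $a$ we replace $m$ by $m+ab$, sum over $1\le b\le B$, and insert
the formula $\hat\rho(u)=\int\rho(t)e(tu)\,dt$. Minkowski's inequality then gives
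\begin{equation}\label{shift}
B^s\int_0^1|f|^s\ll\int_0^1\Big|\sum_{|m|\le3M}e(m\alpha)W(\bar am,a\alpha)
\Big|^sd\alpha,
\end{equation}
where $W(x,\xi)=\sum_{b=1}^B\bar\chi(x+b)e(b\xi)$.

For any finite set $\cM$ of integers, and any trigonometric polynomials $W_m$
with frequencies in $[1,B]$, we have
\begin{equation}\label{sep}
\int_0^1\Big|\sum_{m\in\cM}e(m\alpha)W_m(a\alpha)\Big|^sd\alpha\ll
(\#\cM)^{s-2}B\sum_{m\in\cM}\int_0^1|W_m|^s.
\end{equation}
To see this, extend the map $(W_m)\mapsto\sum_me(m\alpha)W_m(a\alpha)$ to
arbitrary functions by first applying the Fourier multiplier $\hat\rho(b/B)$ to
each $W_m$. The resulting operator has norm $O(\#\cM)$ on $L^\infty$. It has
norm $O(B^{1/2})$ on $L^2$, because an integer has $O(B)$ representations as
$m+ab$ with $|b|\le2B$. The Riesz--Thorin theorem now gives (\ref{sep}).

The $O(B)$ multiples $m$ of $a$ contribute $O(B^{2s})$ to (\ref{shift}). For
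the pairs $a,m$ with $a\nmid m$ the residues $\bar am\bmod q$ are distinct,
since $6AM<q$ and the $a$ are prime. Applying (\ref{sep}) and averaging over
$a$, we find that
\[\int_0^1|f|^s\ll B^s+\frac{M^{s-2}\log q}{AB^{s-1}}
\sum_{x\bmod q}\int_0^1|W(x,\xi)|^sd\xi.\]

The last mean value is a sum of complete character sums, indexed by the
solutions of $b_1+\dots+b_r=b_{r+1}+\dots+b_{2r}$. There are $O(B^r)$
solutions in which no value occurs exactly once. If $b_1$, say, occurs exactly
once, Lemma \ref{weil} gives the bound $q^{1/2+\ep}\prod_{i\ge2}(q,u_i)^{1/2}$,
with $u_i=b_i-b_1\ne0$. Any one of the $u_i$ is determined by the others. Using
$(q,u_2)^{1/2}(q,u_3)^{1/2}\le(q,u_2)+(q,u_3)$ and (\ref{gcd}), we conclude that
\[\sum_{x\bmod q}\int_0^1|W(x,\xi)|^sd\xi\ll qB^r+q^{1/2+\ep}B^{s-1}
\ll q^{1/2+\ep}B^{s-1}.\]
Since $B^s\le M^{s-3}q^{1/2}B$, this establishes (\ref{dual}), and with it
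Theorem \ref{t3}.

\section{Products of two primes}

We turn to Lemma \ref{key2}. Let $\kappa>0$ be a small absolute constant, and
let $\ep$ be small in terms of $\kappa$. We shall show that
\begin{equation}\label{goal}
K^{-1}|S_K(N)|^2\ll q^{3/8-\kappa+\ep}
\end{equation}
for all $N$ and $1\le K\le q$. Lemma \ref{smooth} with $R=0$, together with
periodicity, then gives Lemma \ref{key2} with $\eta=\kappa/3$. By partial
summation, the case $r=3$ of (\ref{burgess}) and the case $r=4$ of Theorem
\ref{t3} bound the left side of (\ref{goal}) by $K^{1/3}q^{2/9+\ep}$ and by
$K^{-1/2}q^{2/3+\ep}$. We may therefore assume that
\begin{equation}\label{range}
q^{11/24-3\kappa}\le K\le q^{7/12+2\kappa}.
\end{equation}

We use the notation of \S2 with $Q=p$, and define
\[\cK(k):=p^{-1/2}\sum_{x\bmod p}F_1(x)e(-kx/p).\]
Thus $\cK(0)\ll p^{-1/2}$. Two lemmas will be needed. The first is proved by
the method for sums of products set out by Fouvry, Kowalski and Michel
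\cite{FKM}.

\begin{lemma}\label{sheaf}
We have $|\cK(k)|\le2$ for $p\nmid k$. If $M<p/2$ and
\[\cK^*(y):=\max_{\phi\in\mathbb{R}}\Big|\sum_{1\le m\le M}\cK(my)e(m\phi)\Big|,\]
then
\[\sum_{y\in\F_p^\times}\cK^*(y)^{10}\ll pM^6+p^{1/2}M^{10}.\]
\end{lemma}

If $d=p$ then $F_1(x)=e(\vartheta\bar x/p)$ with $p\nmid\vartheta$, and $\cK$ is a
normalized Kloosterman sum. If $d\ne p$, expanding $\psi(1+d\bar x)$ by Gauss
sums shows that
\[\cK(k)=\frac{\zeta}{p}\sum_{\substack{x_1,x_2,z\in\F_p^\times\\ x_1x_2=dkz}}
\bar\psi(z)e\Big(\frac{x_1+x_2-z}{p}\Big)\qquad(p\nmid k),\]
where $|\zeta|=1$ and $\zeta$ is independent of $k$. Thus, up to a constant of
modulus $1$ and a dilation, $\cK$ is the normalized trace function of a
hypergeometric sheaf $\cH$, of type $(2,0)$ or $(2,1)$ respectively, whose two
upper characters are trivial.

By Katz \cite[Theorem 8.4.2]{Katz}, $\cH$ is lisse of rank $2$ on
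$\mathbb{G}_m$, pure, and geometrically irreducible. Its monodromy at $0$ is
tame and is a single unipotent Jordan block. Its breaks at $\infty$ are
$\frac12,\frac12$ in the first case and $0,1$ in the second. In particular
$|\cK(k)|\le2$, and the geometric monodromy group contains ${\rm SL}_2$.

Let $\cH_m$ be the pull-back of $\cH$ by $y\mapsto my$. The non-trivial
characters of wild inertia at $\infty$ on $\cH_m\otimes\cH_m^\vee$ are the
Artin--Schreier characters of $\pm\sqrt{\beta my}$ in the first case, and of
$\pm\beta my$ in the second, for a constant $\beta\ne0$. They determine $m$ up to
sign. Hence, for distinct $m,m'\in[1,M]$, neither $\cH_m$ nor its dual is
geometrically a rank one twist of $\cH_{m'}$. By the Goursat--Kolchin--Ribet
criterion \cite[Proposition 1.8.2]{Katz}, the geometric monodromy group of a
direct sum of distinct $\cH_m$ contains the product of the groups ${\rm SL}_2$.

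If some value occurs exactly once among $m_1,\dots,m_{10}\in[1,M]$, it follows
that a tensor product of the sheaves $\cH_{m_i}$ or their duals has no
geometric coinvariants. Its rank and Swan conductors are bounded, so Deligne's
theorem \cite{Del} gives
\[\sum_{y\in\F_p^\times}\prod_{i=1}^5\cK(m_iy)\overline{\cK(m_{i+5}y)}\ll p^{1/2}.\]
There are $O(M^5)$ other tuples. Finally, a trigonometric polynomial $f$ with
frequencies in $[1,M]$ satisfies $\max|f|^{10}\le5M\int_0^1|f|^{10}$, by
Cauchy's inequality applied to $f^5$. The integral imposes a linear relation
on the $m_i$, so the sum in the lemma is $O(M(pM^5+p^{1/2}M^9))$, as claimed.

The second lemma uses lattices, somewhat as in \cite[\S4]{HB}, together with a
factorization familiar from the work of Cilleruelo and Garaev \cite{CG}.

\begin{lemma}\label{mult}
Let $\gamma$ be real, $L\ge1$, $4L^2<p$ and $1\le X<p/2$. For $y\bmod p$ let
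$\mu(y)$ count the triples $(l,l',h)$, with $l\ne l'$ primes in $(L,2L]$ and
$h\in\Z$, such that
\[|h-(l'-l)\gamma|\le X,\qquad h\equiv ll'y\pmod p.\]
If $\Lambda\ge C(1+L^3X/p)$, with $C$ a large absolute constant, then
\[\sum_{y:\ \mu(y)>\Lambda}\mu(y)\ll p^{\ep}L^2(1+L/\Lambda)(1+X/\Lambda).\]
\end{lemma}

The lattice $\Gamma_y=\{(k,j,h)\in\Z^3:h\equiv ky\bmod p\}$ has determinant $p$.
We give $\mathbb{R}^3$ the norm
\[|(k,j,h)|=\max\{|k|/(4L^2),\ |j|/L,\ |h-j\gamma|/X\}.\]
Each triple counted by $\mu(y)$ yields a point $(ll',l'-l,h)\in\Gamma_y$ of norm
at most $1$. The pair $(ll',l'-l)$ is primitive and determines the triple, so
distinct triples give non-proportional pairs.

If these points span $\mathbb{R}^3$, the standard volume bound for lattice
points gives $\mu(y)\ll L^3X/p$. Hence, if $\mu(y)>\Lambda$, they generate a
lattice of rank $2$, on which the projection to $(k,j)$ is injective. This
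lattice has a reduced basis with $|\bb_1|\le|\bb_2|\le1$, and our points take
the form $\lambda_1\bb_1+\lambda_2\bb_2$ with $\lambda_i\ll1/|\bb_i|$. Let $\bb$ be
the first basis vector whose $k$-coordinate is non-zero. We claim that
\begin{equation}\label{short}
\mu(y)\ll p^{\ep}/|\bb|.
\end{equation}

If $\bb=\bb_2$ then $\lambda_2$ determines $ll'$, and the claim is clear. If
$\bb=\bb_1$, choose a basis vector $(k_0,j_0,h_0)$ with $j_0\ne0$. Our points lie
on $O(1/|\bb_1|)$ lines parallel to this vector, with $O(1/|\bb_1|)$ points on
each. The quantity $u=j_0k-k_0j$ is constant on each line, and takes different
values on different lines. Moreover
\[(j_0l-k_0)(j_0l'+k_0)=j_0u-k_0^2.\]
The right side vanishes for at most one line. On each other line the divisor
bound leaves $O(p^{\ep})$ pairs $l,l'$. This proves (\ref{short}).

The $k$-coordinate of $\bb$ satisfies $0<|k|\le4L^2<p$, so $\bb$ determines $y$.
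Counting the possible vectors $\bb$, we see that for $\Lambda'\ge\Lambda$ the
number of $y$ with $\mu(y)>\Lambda'$ is
\[\ll p^{\ep}(L^2/\Lambda')(1+L/\Lambda')(1+X/\Lambda').\]
The lemma follows on summing over dyadic $\Lambda'$.

We are ready to prove (\ref{goal}). Put
\[L=\max(1,dq^{-3/8+\kappa}),\qquad X=q^{\ep}KL/d,\qquad M=8Lp/K.\]
By (\ref{range}) we have $2L<d$, $1\le X<p/2$ and $M<p/2$. Write
$w(n)=\rho((n-N)/K)$. For each prime $l\in(L,2L]$ we have
\[S_K(N)=\sum_{u\bmod d}\chi_1(u)\chi_1(l)\sum_{n\equiv lu\bmod d}w(n)\psi(n).\]
We average over $l$ and apply Cauchy's inequality to the sum over $u$. This
gives
\[|S_K(N)|^2\ll q^{\ep}dL^{-2}\sum_{l,l'}\sum_h|U(l,l',h)|,\]
where
\[U(l,l',h)=\sum_{l'n-ln'=dh}w(n)w(n')F_h(ln').\]
The terms with $|h-(l'-l)N/d|>X$ are negligible. For each pair $l,l'$ at most
one remaining $h$ is divisible by $p$. For this $h$ we use the trivial bounds
$U\ll K$ if $l=l'$, and $U\ll K/L$ if $l\ne l'$. These terms contribute
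$O(q^{\ep}Kd/L)$.

When $p\nmid h$, Fourier inversion and (\ref{dil}) give
\[F_h(x)=p^{-1/2}\sum_{u\bmod p}\cK(hu)e(ux/p).\]
If $l=l'$ then $l\mid h$, and $n'$ runs over $\Z$. The weight $w(n)w(n')$ has
Fourier transform $O(K)$, supported on $\|\xi\|\le4/K$. Thus
$U\ll K/p+p^{1/2}\ll p^{1/2}$, and these terms contribute $O(q^{\ep}Kp^{1/2})$.

If $l\ne l'$ we have $(n,n')=(n_0+lt,n_0'+l't)$ with $t\in\Z$. The weight
$W(t)=w(n)w(n')$ satisfies $\sum_t|W(t)|\ll K/L$, and $\hat W(\xi)=0$ for
$\|\xi\|>8L/K$. Writing $y\equiv h\overline{ll'}\bmod p$, we get
\begin{align*}
U(l,l',h)&=p^{-1/2}\sum_tW(t)\sum_{|m|\le M}\cK(my)
e\Big(\frac{m(t+\overline{l'}n_0')}p\Big)\\
&\ll KL^{-1}p^{-1/2}\{p^{-1/2}+\cK^*(y)+\cK^*(-y)\}.
\end{align*}
Define $\mu(y)$ as in Lemma \ref{mult}, with $\gamma=N/d$, and note that
$\mu(-y)=\mu(y)$. Collecting our estimates, we obtain
\begin{equation}\label{main2}
K^{-1}|S_K(N)|^2\ll q^{\ep}\{d/L+p^{1/2}+Lp^{1/2}\Theta\},
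\end{equation}
where
\[\Theta:=\frac1{L^2XM}\sum_{y\in\F_p^\times}\mu(y)\cK^*(y)\ll1.\]

Here $d/L\le q^{3/8-\kappa}$ and $p^{1/2}\le q^{1/3}$. If $L>1$ then
$Lp^{1/2}=d^{1/2}q^{1/8+\kappa}$. Thus (\ref{goal}) holds if
$d\le q^{1/2-4\kappa}$. In the remaining case $Lp^{1/2}\le q^{3/8+\kappa}$, and it
suffices to show that $\Theta\ll q^{-2\kappa}$.

In this case there is a $\theta\in[11/24,7/12]$ such that, up to factors
$q^{O(\kappa)}$,
\[p=q^{1/2},\qquad L=q^{1/8},\qquad X=q^{\theta-3/8},\qquad M=q^{5/8-\theta}.\]
We take $\Lambda=C(q^{1/15}+L^3X/p)$. For $\mu(y)>\Lambda$ we use Lemma \ref{mult}
and the bound $\cK^*(y)\le2M$. For $\mu(y)\le\Lambda$ we use H\"older's
inequality, Lemma \ref{sheaf} and the bound $\sum_y\mu(y)\ll L^2X$. Hence
\[\Theta\ll q^{\ep}\Big(1+\frac L\Lambda\Big)\Big(\frac1X+\frac1\Lambda\Big)
+\Big\{\frac{\Lambda(pM^{-4}+p^{1/2})}{L^2X}\Big\}^{1/10}.\]
Since $X\ge q^{1/12-O(\kappa)}$, the first term is $O(q^{-1/120+O(\kappa)})$. The
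expression in braces is $O(q^{E(\theta)+O(\kappa)})$, where
\[E(\theta)=\max(\tfrac1{15},\theta-\tfrac12)+\max(4\theta-2,\tfrac14)
+\tfrac18-\theta.\]
This function is convex, with $E(11/24)=-1/60$ and $E(7/12)=-1/24$. It follows
that $\Theta\ll q^{-1/600+O(\kappa)}$, the constant in $O(\kappa)$ being absolute.
For small enough $\kappa$ this is $O(q^{-2\kappa})$, and the proof of Lemma
\ref{key2} is complete.

\section{Deduction of Theorems \ref{t1} and \ref{t2}}

For Theorem \ref{t1} we return to the notation $B=d^{1/2}Q^{1/(2r)}$ with
$Q=q/d$, and put
\[\Omega:=H^{2r-2}q^{1/2}Q^{1/(2r)}=H^{2r-2}BQ^{1/2}.\]
The bounds claimed in (i) and (ii) are $q^{\ep}\Omega$ and $q^{\ep}\Omega^{3/2}$. By
Lemma \ref{key1}, the indices with $T_j>q^{\ep}(BH)^{1/2}$ make an acceptable
contribution to both. We may therefore assume that $T_j\le q^{\ep}(BH)^{1/2}$ for
all $j$. As $T_j\le H$, we then have
\begin{equation}\label{small}
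T_j^r\ll q^{\ep}BH^{r-1}.
\end{equation}

Since $B\le Q^{1/r}\le Q^{1/2}$, the square of (\ref{small}) gives (i) for
$J=1$. If $H\ge d^{1/2}q^{1/(2r-2)}$ we may apply (\ref{shao}) with $r-1$ in
place of $r$. This yields
\[\sum_jT_j^{2r}\ll q^{\ep}BH\cdot H^{2r-4}q^{1/2+1/(2r-2)}
=q^{\ep}\Omega\,\frac{d^{1/2}q^{1/(2r-2)}}{H}\le q^{\ep}\Omega,\]
which proves (i). For (ii) we combine (\ref{small}) with (\ref{shao}) to get
\[\sum_jT_j^{3r}\ll H^{3r-3}q^{1/2+1/r+\ep}d^{1/2-1/(2r)}.\]
This is $O(q^{\ep}\Omega^{3/2})$ provided that $d^{2r+1}\le q^{r-1}$. For $r=2$
that is our assumption $d\le q^{1/5}$, and for $r\ge4$ it follows from
$d\le q^{1/(r+1)}$. Theorem \ref{t1} is proved.

For Theorem \ref{t2} we take $c=\eta/32$, with $\eta$ as in Lemma \ref{key2}.
Theorem \ref{t1} shows that
\[S(N;H)\ll H^{1/2}q^{3/16+\ep}d^{-1/16}\]
for any divisor $d\le q^{1/3}$ of $q$. This gives the first assertion if
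$q/P\le q^{1/3}$, or if $q$ has a divisor in $[q^{\eta/2},q^{1/3}]$.

Suppose that neither holds. Let $m$ be the product, with multiplicity, of the
prime factors of $q$ below $q^{\eta/2}$. Then $m<q^{\eta/2}$, since otherwise some
partial product would lie in $[q^{\eta/2},q^{\eta}]$. All other prime factors
exceed $q^{1/3}$, so there are at most two of them, counted with multiplicity.
Since $q/P>q^{1/3}>m$, there are exactly two. Thus $q/m$ is a modulus of the
type considered in Lemma \ref{key2}, and it is prime to $m$.

We split $S(N;H)$ into residue classes modulo $m$. Each class gives, up to a
factor of modulus at most $1$, a sum of a primitive character modulo $q/m$
over an interval of length at most $H$. Hence
\[S(N;H)\ll mH^{1/2}q^{3/16-\eta}\le H^{1/2}q^{3/16-\eta/2},\]
which proves the first assertion in this case too. The second follows from
$\sum_jT_j^6\le(\max_jT_j)^2\sum_jT_j^4$ and the case $r=2$ of (\ref{shao}).

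\end{document}
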